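\documentclass{article}
\usepackage{amssymb,amsmath,theorem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theorembodyfont{\rmfamily}
\newtheorem{example}{Example}
\newenvironment{proof}{\medskip\noindent{\bf Proof. }}{\hfill$\square$\medskip}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\dist{\text{\rm dist}}

\title{\bf Pleijel's Theorem for Steklov Eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the analogue of Pleijel's nodal domain theorem for the Steklov problem
in every dimension at least three, for bounded Lipschitz domains and for
compact manifolds with boundary. The constant is smaller than the classical
Pleijel constant in the dimension of the boundary. For example, the $k$-th
Steklov eigenfunction of a Lipschitz domain in $\R^3$ has fewer than $0.692\,k$
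nodal domains if $k$ is large, and here $0.692$ cannot be replaced by $0.636$.
In the plane there is no such theorem.
\end{abstract}

\section{Introduction}

Two classical theorems limit the number of nodal domains of a vibrating
membrane. By Courant's Theorem, the $k$-th eigenfunction has at most $k$ of
them. By Pleijel's Theorem, this bound is asymptotically too large by a
constant factor.

Pleijel \cite{Pl} treated the Dirichlet problem in the plane, and B\'erard and
Meyer \cite{BM} extended his result to manifolds. The Neumann problem was
settled by Polterovich \cite{Po} and L\'ena \cite{Le}, and for Lipschitz
domains by De Ponti, Farinelli and Violo \cite{DFV}; for the Robin problem, see
Hassannezhad and Sher \cite{HS}. For comparison, we recall the version without
boundary. Let $\nu(u)$ be the number of {\it nodal domains} of a function $u$,
that is, of connected components of $\{u\not=0\}$. Let $\omega_d$ be the volume
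of the unit ball in $\R^d$, let $j^2$ be its first Dirichlet eigenvalue (so
$j=j_{d/2-1,1}$ is a Bessel zero), and put
\[
\gamma_d=\frac{(2\pi)^d}{\omega_d^2\,j^d}.
\]
Then $\gamma_2=0.691\dots$, $\gamma_3=0.455\dots$, and $\gamma_d<1$ for all
$d\ge2$ \cite{BM}.

\begin{theorem}[Pleijel, B\'erard--Meyer]\label{THM:BM}
If $\varphi_k$ is an eigenfunction for the $k$-th eigenvalue of the Laplacian
on a closed Riemannian manifold of dimension $d\ge2$, then
$\limsup_{k\to\infty}\nu(\varphi_k)/k\le\gamma_d$.
\end{theorem}

Bourgain \cite{Bo} and Steinerberger \cite{St} in the plane, and Donnelly
\cite{Do} on manifolds, showed that the constant can be lowered slightly,
because equal balls do not tile space.

Courant's Theorem also holds for the Steklov problem, in which the spectral
parameter appears in the boundary condition (Kuttler and Sigillito \cite{KS};
see Girouard and Polterovich \cite{GP} for a survey of nodal questions for this
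problem). On the disk, Courant's bound is attained infinitely often. Whether it
admits Pleijel's improvement in higher dimensions has, to our knowledge,
remained open.

We show that it does, with the Pleijel constant of the boundary and with the
additional gain from packing. A nodal domain may be much wider inside the body
than on its surface, so we do not measure it by its boundary part alone.
Instead, we average the areas of its cross sections at all depths, with an
exponential weight. This average satisfies a sharp Faber--Krahn inequality.

\section{The main result}

Let $\Omega$ be a bounded connected Lipschitz domain in $\R^{d+1}$, or the
interior of a smooth compact connected $(d+1)$-dimensional Riemannian manifold
with nonempty boundary. Put $\Sigma=\partial\Omega$. We write $|A|$ for the
$d$-dimensional measure of a subset of $\Sigma$ or of $\R^d$. A nonzero real
function $u\in H^1(\Omega)$ is a {\it Steklov eigenfunction} with eigenvalue
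$\sigma$ if
\begin{equation}\label{EQ:WEAK}
\int_\Omega\nabla u\cdot\nabla w=\sigma\int_\Sigma uw
\qquad\text{for all } w\in H^1(\Omega).
\end{equation}
Thus $u$ is harmonic, and its outer normal derivative is $\sigma u$. Nodal
domains are always taken in $\Omega$. The eigenvalues
$0=\sigma_1<\sigma_2\le\cdots$ satisfy the Weyl law
\begin{equation}\label{EQ:WEYL}
\lim_{k\to\infty}\frac{k}{\sigma_k^d}=\frac{\omega_d|\Sigma|}{(2\pi)^d}.
\end{equation}
This is classical in the smooth case (see \cite{GP}), and is due to Rozenblum
\cite{Ro} for Lipschitz domains.

We use the Faber--Krahn inequality: the first Dirichlet eigenvalue of a
nonempty bounded open set $S\subseteq\R^d$ satisfies
$\lambda_1(S)(|S|/\omega_d)^{2/d}\ge j^2$. We also use its stability
\cite{FMP,BDV}: for every $\eta>0$ there is a $\delta=\delta(d,\eta)>0$ such
that if the left side is at most $j^2+\delta$, then $|S\triangle B|\le\eta|S|$
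for some ball $B$ with $|B|=|S|$.

\begin{theorem}\label{THM:MAIN}
For every $d\ge2$ there is a constant $c_d>0$ such that the following holds.
Let $\Omega$ be as above, and for each $k$ let $u_k$ be any Steklov
eigenfunction with eigenvalue $\sigma_k$. Then
\[
\limsup_{k\to\infty}\frac{\nu(u_k)}{k}\le(1-c_d)\gamma_d .
\]
\end{theorem}

\begin{proof}
We first work in the half-space $H=\{(y,t):~y\in\R^d,\ t>0\}$. For $\tau>0$,
call a function $v\in H^1(H)$ {\it $\tau$-admissible} if it is continuous in
$H$, has bounded support and nonzero trace, and
\[
\int_H|\nabla v|^2\le\tau\int_{\R^d}v(y,0)^2\,dy .
\]
For almost every $t$ we have $v(\cdot,t)\in H^1(\R^d)$, and we consider only
such values of $t$. Define
\[
S(t)=\{y:~v(y,t)\not=0\},\qquad
\alpha(t)=\frac{|S(t)|}{\omega_dj^d},\qquad
\mu(t)=\frac{\int v(y,t)^2\,dy}{\int|\nabla_yv(y,t)|^2\,dy},
\]
where $\mu(t)=0$ if $S(t)$ is empty. Since $v(\cdot,t)\in H^1_0(S(t))$, the
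Faber--Krahn inequality and the concavity of $x^{2/d}$ give
\begin{equation}\label{EQ:FK}
\mu\le\alpha^{2/d}\le1+\frac2d(\alpha-1).
\end{equation}
Hence both terms of
\begin{equation}\label{EQ:DEF}
F(t)=\Big(\frac2d(\alpha-1)+1-\mu\Big)+\frac{(1-\mu)^2}{\mu+4t^2}
\end{equation}
are nonnegative.

\begin{claim}\label{CL:ONE}
If $v$ is $1$-admissible, then
\[
\int_0^\infty2e^{-2t}\alpha(t)\,dt\ge1+\int_0^\infty2e^{-2t}F(t)\,dt .
\]
\end{claim}

To see this, put $f(t)=\|v(\cdot,t)\|_{L^2}$ and
$E(t)=\int|\nabla_yv(y,t)|^2\,dy$, and normalize $v$ so that $f(0)=1$. Then
$f\in H^1(0,\infty)$ and $|f'(t)|\le\|\partial_tv(\cdot,t)\|_{L^2}$, so
$\int_0^\infty(f'^2+E)\,dt\le1$. Write $f=e^{-t}+g$. Since $g(0)=0$,
integration by parts gives
\[
\int_0^\infty f'^2\,dt-1=\int_0^\infty\big(g'^2-2ge^{-t}-e^{-2t}\big)\,dt .
\]
By Hardy's inequality $\int g'^2\,dt\ge\int g^2/(4t^2)\,dt$, it follows that
\begin{equation}\label{EQ:G}
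\int_0^\infty\Big(\frac{g^2}{4t^2}+E-2ge^{-t}-e^{-2t}\Big)\,dt\le0 .
\end{equation}
Fix $t$, and let $s=e^tf(t)$. If $\mu>0$, then $E=f^2/\mu$, and the integrand
in \eqref{EQ:G} is $e^{-2t}$ times
\[
\frac{(s-1)^2}{4t^2}+\frac{s^2}{\mu}-2s+1 .
\]
The minimum of this quadratic polynomial in $s$ is
\[
\frac{(1+4t^2)(1-\mu)}{\mu+4t^2}=1-\mu+\frac{(1-\mu)^2}{\mu+4t^2}
=F-\frac2d(\alpha-1).
\]
If $\mu=0$, then $s=E=0$, and the integrand is exactly $e^{-2t}$ times this
value. So \eqref{EQ:G} implies that
$\int e^{-2t}(\alpha-1)\,dt\ge\frac d2\int e^{-2t}F\,dt$. As $d\ge2$ and
$F\ge0$, Claim \ref{CL:ONE} follows.

\medskip

Next we consider several functions at once. The use of packing here follows the
idea of \cite{Bo,St,Do}. For $Q\subseteq\R^d$, let $Q^r$ denote the closed
$r$-neighborhood of $Q$.

\begin{claim}\label{CL:MANY}
There is a constant $c_d>0$ with the following property. Let $Q\subseteq\R^d$
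be compact, and let $v_1,\dots,v_N$ be $\tau$-admissible functions that vanish
outside $Q\times(0,\infty)$ and satisfy $v_iv_l=0$ for $i\not=l$. Then
\[
N\le(1-c_d)\frac{|Q^{3j/\tau}|\,\tau^d}{\omega_dj^d}.
\]
\end{claim}

By scaling, we may assume that $\tau=1$. Put $M=|Q^{3j}|/(\omega_dj^d)$, and
let $S_i$, $\alpha_i$, $\mu_i$ and $F_i$ be associated with $v_i$ as above.

There is a number $0<\theta<1$, depending only on $d$, such that any $p$
disjoint open balls $B(y_i,r)$ in $\R^d$ satisfy
\begin{equation}\label{EQ:PACK}
p\,\omega_dr^d\le\theta\,\Big|\bigcup_iB(y_i,2r)\Big| .
\end{equation}
Indeed, at most $5^d$ centers lie within distance $4r$ of $y_i$. So the Voronoi
cell of $y_i$ contains the intersection of $B(y_i,2r)$ with $5^d$ (not
necessarily distinct) supporting half-spaces of $B(y_i,r)$. The volume of such
an intersection depends continuously on the normals, and it is larger than
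$\omega_dr^d$ because $d\ge2$. Compactness gives \eqref{EQ:PACK}.

Put $r=\theta^{1/(2d)}j<j$. Choose $0<\eta<1$ so small that if two balls of
radius $j$ intersect in measure at most $2\eta\omega_dj^d$, then their centers
are at least $2r$ apart. Call a set $S$ {\it round} if
$|S\triangle B|\le\eta\omega_dj^d$ for some ball $B$ of radius $j$. For a fixed
$t$, the sets $S_i(t)$ are disjoint subsets of $Q$. The balls that approximate
the round ones therefore meet $Q$, and their centers are at least $2r$ apart.
By \eqref{EQ:PACK}, at most $\theta|Q^{3j}|/(\omega_dr^d)=\sqrt\theta M$ of the
sets $S_i(t)$ are round.

Suppose that $t\le1$ and $F_i(t)\le\delta$. The second term in \eqref{EQ:DEF}
shows that $(1-\mu_i)^2\le\delta(\mu_i+4)$, so $\mu_i(t)$ is close to $1$ if
$\delta$ is small. The first term then shows that $\alpha_i(t)$ is close to $1$
as well. Since $\lambda_1(S_i(t))\le1/\mu_i(t)$, the stability of the
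Faber--Krahn inequality lets us choose $\delta=\delta(d)>0$ so that $S_i(t)$
must be round. Thus $\sum_iF_i(t)\ge\delta(N-\sqrt\theta M)$ for $t\le1$.

By disjointness, $\sum_i\alpha_i(t)\le M$ for all $t$. Summing Claim
\ref{CL:ONE} over $i$, and writing $\kappa=(1-e^{-2})\delta$, we get
\[
M\ge N+\kappa(N-\sqrt\theta M).
\]
This proves Claim \ref{CL:MANY}, with
$c_d=\kappa(1-\sqrt\theta)/(1+\kappa)$.

\medskip

We now turn to a Lipschitz domain $\Omega\subseteq\R^{d+1}$. Below, $C$ denotes
various constants depending only on $\Omega$. Let $\rho(x)=\dist(x,\Sigma)$.
For $w\in H^1(\Omega)$, measurable $A\subseteq\Sigma$ and $\sigma\ge1$, we have
\begin{align}
\int_Aw^2&\le C|A|^{1/d}\Big(\int_\Omega|\nabla w|^2+\int_\Sigma w^2\Big),
\label{EQ:TRACE}\\
\int_\Omega\frac{w^2}{(\rho+1/\sigma)^2}&\le
C\Big(\int_\Omega|\nabla w|^2+\sigma\int_\Sigma w^2\Big).\label{EQ:HARDY}
\end{align}
The expression in parentheses in \eqref{EQ:TRACE} is equivalent to
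$\|w\|_{H^1}^2$. So \eqref{EQ:TRACE} follows from H\"older's inequality and the
trace embedding $H^1(\Omega)\to L^{2d/(d-1)}(\Sigma)$. The same equivalence
bounds the part of the integral in \eqref{EQ:HARDY} that comes from points away
from $\Sigma$. In a Lipschitz chart, $\rho$ is comparable to the height $t$
above the boundary, and on each vertical segment Hardy's inequality gives
\[
\int_0^h\frac{w(t)^2\,dt}{(t+1/\sigma)^2}
\le2\int_0^h\frac{(w(t)-w(0))^2}{t^2}\,dt+2\sigma w(0)^2
\le8\int_0^hw'(t)^2\,dt+2\sigma w(0)^2 .
\]
Integrating over the segments in finitely many charts, we get
\eqref{EQ:HARDY}.

Fix a small $\eps>0$. For a unit vector $e$, use orthonormal coordinates
$(y,t)$ in which $e$ points along the $t$-axis, and let
\[
\Gamma(e,r)=\{(y,t):~t>\eps|y|,\ |y|^2+t^2<r^2\}.
\]
The set $\Sigma(e,r)$ of points $z\in\Sigma$ with
$z+\Gamma(e,r)\subseteq\Omega$ is closed. By Rademacher's Theorem, $\Sigma$ has
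a tangent plane at almost every point. Such a point lies in $\Sigma(e,r)$ if
$e$ is close enough to the inner normal and $r$ is small enough. So countably
many of these sets cover almost all of $\Sigma$. By inner regularity, there are
disjoint nonempty compact sets $K_l\subseteq\Sigma(e_l,r_l)$ $(l=1,\dots,m)$
such that $K_l$ has diameter less than $r_l/2$, and their union $K$ satisfies
\begin{equation}\label{EQ:K}
|\Sigma\setminus K|\le\eps^{d+1}.
\end{equation}

Let $u$ be an eigenfunction whose eigenvalue $\sigma$ is large (depending on
all these choices). For a nodal domain $D$, let $w_D$ be equal to $u$ on $D$
and to $0$ elsewhere. This function is locally Lipschitz in $\Omega$, and its
gradient is $\nabla u$ on $D$ and $0$ almost everywhere else. So
$w_D\in H^1(\Omega)$. The trace operator commutes with taking absolute values
and minima. Hence the traces of different functions $w_D$ have essentially
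disjoint supports, and so do the traces of $w_D$ and $u-w_D$. Using $w_D$ in
\eqref{EQ:WEAK}, we get $\int_\Omega|\nabla w_D|^2=\sigma\int_\Sigma w_D^2$. In
particular, the trace of $w_D$ is nonzero. We rescale each $w_D$ so that
\[
\int_\Sigma w_D^2=1,\qquad\int_\Omega|\nabla w_D|^2=\sigma .
\]

Call $D$ {\it exceptional} if the trace of $w_D$ is nonzero on a subset of
$\Sigma\setminus K$ of measure larger than $(\eps/\sigma)^d$. By \eqref{EQ:K},
there are at most $\eps\sigma^d$ exceptional nodal domains. For any other $D$,
\eqref{EQ:TRACE} gives
\begin{equation}\label{EQ:MASS}
\sum_{l=1}^m\int_{K_l}w_D^2\ge1-C\eps .
\end{equation}

Consider the cutoff functions
\[
\chi_l(x)=\max\big\{0,\ 1-\eps\log\big(1+\sigma\,\dist(x,K_l)\big)\big\}.
\]
We have $\chi_l=1$ on $K_l$ and $|\nabla\chi_l|\le\eps/(\rho+1/\sigma)$.
Furthermore, $\chi_l$ vanishes at distance more than $R/\sigma$ from $K_l$,
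where $R=e^{1/\eps}$. Since $\sigma$ is large, the functions $\chi_l$ have
disjoint supports, and $R/\sigma<r_l/2$ for all $l$. Put $\chi=\sum_l\chi_l$.
By \eqref{EQ:HARDY},
\[
\sum_{l=1}^m\int_\Omega|\nabla(\chi_lw_D)|^2
\le\big(\|\nabla w_D\|_{L^2}+\|w_D\nabla\chi\|_{L^2}\big)^2\le(1+C\eps)\sigma .
\]
Comparing with \eqref{EQ:MASS}, we can assign to each non-exceptional $D$ an
index $l$ such that
\begin{equation}\label{EQ:LOCAL}
\int_{K_l}w_D^2>0\qquad\text{and}\qquad
\int_\Omega|\nabla(\chi_lw_D)|^2\le(1+C\eps)\,\sigma\int_{K_l}w_D^2 .
\end{equation}

Let $N_l$ be the number of nodal domains assigned to $l$. To bound it, we use a
sawtooth region, a familiar device in harmonic analysis. In the coordinates
belonging to $e_l$, let
\[
\psi(y)=\min_{(y',t')\in K_l}\big(t'+\eps|y-y'|\big),\qquad
U=\{(y,t):~t>\psi(y)\}.
\]
The function $\psi$ is $\eps$-Lipschitz. A point of $U$ within distance $r_l/2$
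of $K_l$ belongs to $z+\Gamma(e_l,r_l)$ for some $z\in K_l$, and hence to
$\Omega$. In particular, $K_l$ does not meet $U$. Since $t\ge\psi(y)$ on $K_l$,
it follows that $K_l$ lies on the graph of $\psi$.

For $D$ assigned to $l$, we can therefore define
\[
v_D(y,t)=(\chi_lw_D)\big(y,\,t+\psi(y)\big)\qquad((y,t)\in H),
\]
where the product is taken to be $0$ wherever $\chi_l=0$. This function is
continuous in $H$ and belongs to $H^1(H)$. The change of variables preserves
volume, so
\[
\int_H|\nabla v_D|^2\le(1+\eps)^2\int_\Omega|\nabla(\chi_lw_D)|^2,\qquad
\int_{K_l}w_D^2\le\sqrt{1+\eps^2}\int_{\R^d}v_D(y,0)^2\,dy .
\]
(The second inequality follows from the area formula for functions smooth up to
$\Sigma$, and extends to $H^1(\Omega)$ by density.) By \eqref{EQ:LOCAL}, the
functions $v_D$ are $\tau$-admissible with $\tau=(1+C\eps)\sigma$. Their
pairwise products are $0$, and they vanish unless $y\in P_l^{R/\sigma}$, where
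$P_l$ is the projection of $K_l$ to the $y$-space. Claim \ref{CL:MANY} gives
\[
N_l\le(1-c_d)\frac{\big|P_l^{(R+3j)/\sigma}\big|\,(1+C\eps)^d\sigma^d}
{\omega_dj^d}.
\]
As $P_l$ is compact, the measure on the right tends to $|P_l|\le|K_l|$ when
$\sigma\to\infty$. Summing over $l$ and adding the exceptional domains, we
obtain
\[
\limsup_{k\to\infty}\frac{\nu(u_k)}{\sigma_k^d}
\le\eps+(1-c_d)(1+C\eps)^d\frac{|\Sigma|}{\omega_dj^d}.
\]

On a manifold, we choose each $K_l$ inside a boundary chart in which the metric
is within a factor of $1+\eps$ of the Euclidean metric, and construct the cones
and the function $\psi$ in this chart. Inequalities \eqref{EQ:TRACE} and
\eqref{EQ:HARDY} remain valid, and the estimates made in the charts change only
by factors of $1+C\eps$. So the last inequality holds in both cases. Letting
$\eps\to0$ and using \eqref{EQ:WEYL}, we get the theorem.
\end{proof}

We record the consequences for Courant's bound and for three-dimensional
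bodies.

\begin{corollary}\label{COR:THREE}
If $\dim\Omega\ge3$, then there are only finitely many $k$ for which an
eigenfunction with eigenvalue $\sigma_k$ has $k$ nodal domains. If
$\dim\Omega=3$, then for all large $k$, every such eigenfunction has fewer than
$0.692\,k$ nodal domains.
\end{corollary}

The proof also yields the weighted Faber--Krahn inequality mentioned in the
introduction.

\begin{corollary}\label{COR:FK}
If $d\ge2$ and $v$ is $\tau$-admissible in the half-space $H$, then
\[
\int_{\{v\not=0\}}2\tau e^{-2\tau t}\,dy\,dt\ge\frac{\omega_dj^d}{\tau^d}.
\]
The constant is best possible.
\end{corollary}

\begin{proof}
The inequality follows from Claim \ref{CL:ONE} by scaling. Let $0<\tau'<\tau$,
and let $\varphi$ be the first Dirichlet eigenfunction of a ball of radius
$j/\tau'$ in $\R^d$, extended by $0$. The function $v=\varphi(y)e^{-\tau't}$
satisfies $\int_H|\nabla v|^2=\tau'\int\varphi^2$. So it becomes
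$\tau$-admissible when it is cut off at a sufficiently large depth. The
integral in the corollary is then at most $\omega_d(j/\tau')^d$, and we can let
$\tau'\to\tau$.
\end{proof}

\section{Examples}

The assumption on the dimension cannot be dropped.

\begin{example}
On the unit disk, $r^m\cos m\vartheta$ $(m\ge1)$ is a Steklov eigenfunction
with eigenvalue $m=\sigma_{2m}$, and it has $2m$ nodal domains. So Courant's
bound is attained for every even $k$.
\end{example}

We have not determined the best constant in Theorem \ref{THM:MAIN}. For
Lipschitz domains in $\R^3$, the next example shows that it lies between
$2/\pi=0.636\dots$ and $\gamma_2=0.691\dots$.

\begin{example}
Let $\Omega=(-1,1)^2\times(-h,h)$. The harmonic function
\[
u=\sin(ax_1)\sin(ax_2)\sinh(\sqrt2\,ax_3)
\]
is a Steklov eigenfunction with eigenvalue $\sigma=a\cot a$, provided that
$\cot a=\sqrt2\coth(\sqrt2\,ah)$. This equation has a solution in
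$(m\pi,m\pi+\pi/2)$ for every $m\ge1$. As $m\to\infty$, we have
$\sigma\sim\sqrt2\,a$ and $\nu(u)=8(m+1)^2\sim4\sigma^2/\pi^2$. By
\eqref{EQ:WEYL}, the index of $\sigma$ is $k\sim(8+16h)\sigma^2/(4\pi)$. Hence
\[
\frac{\nu(u)}{k}\to\frac{2}{\pi(1+2h)},
\]
and $h$ can be arbitrarily small.
\end{example}

Theorem \ref{THM:MAIN} contains Theorem \ref{THM:BM}, and any improvement of
its constant for manifolds would carry over to the Laplacian.

\begin{example}
Let $X$ be a closed connected $d$-dimensional manifold, and let
$\Omega=X\times(-1,1)$. If $\varphi_i$ is a Laplace eigenfunction on $X$ with
eigenvalue $\lambda_i>0$, then $\varphi_i(y)\sinh(\sqrt{\lambda_i}\,t)$ is a
Steklov eigenfunction with eigenvalue $\sqrt{\lambda_i}\coth\sqrt{\lambda_i}$.
It has $2\nu(\varphi_i)$ nodal domains. By \eqref{EQ:WEYL} and the Weyl law on
$X$, its index is $(2+o(1))i$.
\end{example}

Finally, the average over all depths in Corollary \ref{COR:FK} cannot be
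replaced by the area of the boundary part.

\begin{example}
Let $\varphi$ be the first Dirichlet eigenfunction of the unit ball in $\R^d$,
extended by $0$, with $\|\varphi\|_{L^2}=1$. Let $\widehat\varphi$ be its
unitary Fourier transform. The harmonic extension of $\varphi$ to $H$ has
energy
\[
\int|\xi|\,|\widehat\varphi|^2\,d\xi
<\Big(\int|\xi|^2|\widehat\varphi|^2\,d\xi\Big)^{1/2}=j .
\]
Cutting it off far from the origin, we get a $\tau$-admissible function with
$\tau<j$. The support of its trace has measure
$\omega_d<\omega_dj^d/\tau^d$.
\end{example}

\end{document}
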